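# Descent of Hodge bundles to the Baily–Borel compactification

Claude

*Autonomous unpublished manuscript*

*Abstract.* Consider a polarized integral variation of Hodge structure on the complement of a simple normal crossing divisor in a projective manifold, with monodromy trivial modulo 15, or modulo any two coprime integers greater than 2. We prove that the canonically extended Hodge bundles descend, as topological vector bundles, to the Baily–Borel compactification of the Stein-factorized period image. They are all induced by one continuous map from that space to the compact dual. On a locally symmetric variety of such a level, every automorphic vector bundle therefore extends to the Baily–Borel compactification. A single extension induces both the toroidal and the reductive Borel–Serre canonical extension.

**Contents**

- Introduction
- 1. Equivariant maps to flag manifolds
- 2. Period maps at the boundary
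- 3. The descent theorem
- 4. Locally symmetric varieties
- References

## Introduction

Let $X=\Gamma\backslash D$ be a locally symmetric variety and $\mathcal E$ a homogeneous vector bundle on it. There is a canonical extension $\mathcal E^{\rm tor}$ to a toroidal compactification $X^{\rm tor}$ [Mu], and another, $\overline{\mathcal E}^{\rm red}$, to the reductive Borel–Serre compactification $\overline X^{\rm red}$ [GT], [Z1]. Goresky and Tai conjectured that the second determines the first topologically, and Zucker proved this in [Z2].

Both spaces map onto the Baily–Borel compactification $X^*$, so the simplest explanation would be that both bundles come from $X^*$. The tangent bundle of a Hilbert modular surface does extend to $X^*$ [Hi], but this fails for general $X$ [GP: 1.1]. Attention has therefore gone to Chern classes. Goresky and Pardon lifted these to $H^*(X^*;\mathbb C)$, and asked whether their lifts are integral or rational [GP: 1.6]. Looijenga [Lo] showed that they need not even be real; he also reports earlier work of Nair on the underlying extension class. Esnault and Harris [EH] obtained $\ell$-adic lifts for Shimura varieties of Hodge type.

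We show that the bundles themselves descend under a fixed, small level condition, and that this holds for every period map. For a group $\Gamma$ of integer matrices, the condition is:

**(L)** *$\Gamma$ is trivial modulo each of two coprime integers greater than 2.*

Levels 12 and 15 are examples. Every integral variation satisfies (L) on a finite cover.

Let $S$ be the complement of a simple normal crossing divisor in a projective manifold $\overline S$. Suppose that $S$ carries a polarized integral variation of Hodge structure with unipotent local monodromy. Bakker, Filipazzi, Mauri and Tsimerman [BFMT] proved that its Griffiths line bundle is semiample on $\overline S$. Let $\pi:\overline S\to S^*$ be the resulting morphism with connected fibers. It is the Stein factorization of the map to their Baily–Borel compactification of the period image. Let $\check D$ be the compact dual of the period domain.

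**Theorem A.** *If the monodromy satisfies* (L), *there is a continuous map $f:S^*\to\check D$ such that, for every homogeneous vector bundle $\check{\mathcal E}$ on $\check D$, the corresponding canonical extension $\mathcal E^{\rm can}$ on $\overline S$ is topologically isomorphic to $\pi^*f^*\check{\mathcal E}$.*

**Theorem B.** *Let $X=\Gamma\backslash D$ be a locally symmetric variety with $\Gamma$ satisfying* (L). *There is a continuous map $f:X^*\to\check D$ such that, for every $\mathcal E$, the bundle $f^*\check{\mathcal E}$ pulls back to $\mathcal E^{\rm tor}$ on $X^{\rm tor}$ and to $\overline{\mathcal E}^{\rm red}$ on $\overline X^{\rm red}$.*

At these levels, all characteristic classes thus lift to the Baily–Borel compactification. This holds in integral cohomology, K-theory and cobordism, and the lifts satisfy every relation that holds on $\check D$. The Goresky–Tai conjecture and Mumford's proportionality theorem become formal consequences of the existence of $f$. The map $f$ is neither holomorphic nor canonical in general, and some level condition is necessary; see (4.3).

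The model for our argument is the theorem of Deligne and Sullivan [DS] on the virtual triviality of flat bundles. From it we take reduction at two primes, followed by Sullivan's Hasse principle. Okun [Ok] used that theorem to map a finite cover of a locally symmetric space to its compact dual. Versions for the canonical extension of a flat bundle are due to Deligne and to Iyer and Simpson (see [IS]). These results concern actions that are free or have unipotent isotropy. Our $f$ may also be viewed as a topological, finite-level counterpart of Scholze's Hodge–Tate period map [Sz], on which [EH] rests, though we do not use that map.

Over $S^*$ the isotropy groups are large, and are not unipotent. As a result we must prove that a map *exists*, whereas the Hasse principle only says when two given maps are homotopic. We construct $\ell$-adic maps for all $\ell$. We then use Frobenius weights to place their effect on cohomology in one family, parametrized by an affine space over $\mathbb Q$, where they can be approximated.

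Section 1 carries this out for an arbitrary equivariant map to a flag manifold. Section 2 supplies the map to which it will be applied, namely the conjugate Hodge filtration, extended to the boundary. Theorem A is proved in Section 3 and Theorem B in Section 4.

## 1. Equivariant maps to flag manifolds

Throughout, $G\subset GL_\nu$ is a connected reductive $\mathbb Q$-group, and $\Gamma\subset G(\mathbb Q)\cap GL_\nu(\mathbb Z)$ is a subgroup satisfying (L). Put $p'=p$ for an odd prime $p$, and $2'=4$. By (L), there are two distinct primes $p$ with

$$\Gamma\equiv 1\pmod{p'}.\tag{1.0.1}$$

In topological statements, an algebraic group stands for its complex points.

**(1.1) The untwisting theorem.** Fix a parabolic subgroup $\mathfrak P\subset G_{\mathbb C}$ and put $Z=G/\mathfrak P$. There is a fibration
$$Z\xrightarrow{\ \iota\ }B\mathfrak P\to BG,$$
in which $\iota$ classifies the bundle $G\to Z$.

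A *$\Gamma$-complex* will mean a $\Gamma$-CW complex with finitely many orbits of cells. Stabilizers may be infinite. For $\Lambda\subset\Gamma$, let $H_\Lambda$ be its Zariski closure in $G$. For points $a,b$ of one $\Gamma$-orbit, let $C(a,b)$ be the Zariski closure of $\{\gamma\in\Gamma:\gamma a=b\}$.

Given a $\Gamma$-complex $Y$, let $\mathcal Q(Y)$ be the quotient of $G\times Y$ by the relations
$$(gc,a)\sim(g,b),\qquad c\in C(a,b).$$
This is the $G$-CW complex obtained by replacing each cell $\Gamma/\Lambda\times D^i$ by $G/H_\Lambda\times D^i$. Put $E(Y)=EG\times_G\mathcal Q(Y)$, so that $E(\Gamma/\Lambda)=BH_\Lambda$. There are projections
$$q:E(Y)\to\Gamma\backslash Y,\qquad \kappa:E(Y)\to BG.$$

A $\Gamma$-map $A:Y\to Z$ gives a $G$-map $\mathcal Q(Y)\to Z$, $[g,a]\mapsto gA(a)$. This is well defined because the condition $cA(a)=A(b)$ is Zariski closed in $c$. We obtain a lift of $\kappa$,
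$$\beta:E(Y)\to EG\times_GZ=B\mathfrak P.$$

Now let $u:Y'\to Y$ be a map of $\Gamma$-complexes, and suppose that all stabilizers in $Y'$ are unipotent. Write $\bar u:M\to T$ for the induced map $\Gamma\backslash Y'\to\Gamma\backslash Y$. The spaces $BH_\Lambda$ for the cells of $Y'$ are contractible, so $q':E(Y')\to M$ is an equivalence. We can therefore define
$$b=\beta\circ E(u)\circ q'^{-1}:M\to B\mathfrak P.\tag{1.1.1}$$

**Lemma 1.1.2.** *Let $\mathcal G\to M$ be a principal $G$-bundle with a $G$-map $\mathcal G\to\mathcal Q(Y')$ over $M$. Then $b$ classifies the reduction of $\mathcal G$ to $\mathfrak P$ defined by the composite $\mathcal G\to\mathcal Q(Y')\to\mathcal Q(Y)\to Z$.*

*Proof.* The equivalence $EG\times_G\mathcal G\to M$ factors through $E(Y')$, and the resulting map to $EG\times_GZ$ classifies the reduction. □

The goal of this section is:

**Theorem 1.1.3.** *There is a continuous map $f:T\to Z$ with $\iota\circ f\circ\bar u\simeq b$.*

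When $Y'=Y$ and the action is free, this amounts to the theorem of [DS].

**(1.2) $\ell$-adic sections.** We work in the $\infty$-category of $\ell$-profinite spaces, and write $U_\ell$ for the completion of a space $U$. The following facts are standard ([AM], [Su], [Lu: §3]).

- Completion preserves homotopy colimits. A map of $\ell$-profinite spaces is an equivalence if it is an isomorphism on $\mathbb F_\ell$-cohomology.
- On simply connected spaces of finite type, completion tensors the homotopy groups with $\mathbb Z_\ell$. It therefore preserves fibrations of such spaces.
- A scheme has a functorial $\ell$-profinite homotopy type, whose cohomology is étale cohomology. For a scheme locally of finite type over $\mathbb C$, it is naturally the completion of the space of complex points.

Fix $\ell$, and choose a prime $p\ne\ell$ satisfying (1.0.1). Fix an isomorphism $\mathbb C_p\cong\mathbb C$, and put $\mathrm{Gal}=\mathrm{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p)$. Let $\mathbb B$ be the affinoid subgroup $\{|g-1|\le|p'|\}$ of $GL_\nu$ over $\mathbb Q_p$. It contains $\Gamma$.

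**Lemma 1.2.1.** *For every algebraic $\mathbb Q$-subgroup $H\subset GL_\nu$, the affinoid $H^{\rm an}\cap\mathbb B$ is a closed polydisc.*

*Proof.* Since $|p'|<p^{-1/(p-1)}$, the logarithm identifies $\mathbb B$ with the ball of radius $|p'|$ in the space of matrices. If $g\in H\cap\mathbb B$, the analytic map $t\mapsto\exp(t\log g)$ on the closed unit disc takes values in $H$ at all integers, hence everywhere. Thus $\log g\in\operatorname{Lie}H$. Conversely, the exponential maps the part of the ball in $\operatorname{Lie}H$ into $H$. So the reduced affinoid $H^{\rm an}\cap\mathbb B$ corresponds to a linear section of the ball. □

**Proposition 1.2.2.** i) *The group $\mathrm{Gal}$ acts on $E(Y)_\ell$, naturally in $Y$. For $Y=\Gamma/\Lambda$ this is the usual action on $(BH_\Lambda)_\ell$. The maps $\kappa$ and $q$ are equivariant, where the action on $(\Gamma\backslash Y)_\ell$ is trivial.*

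ii) *The map $q$ has an equivariant section $s_Y:(\Gamma\backslash Y)_\ell\to E(Y)_\ell$, natural in $Y$, such that $\kappa\circ s_Y$ is null-homotopic.*

*Proof.* The spaces $E(Y)$ and $\Gamma\backslash Y$ are the homotopy colimits of their values on the orbits mapping to $Y$. In other words, both functors are homotopy left Kan extensions from the category of transitive $\Gamma$-sets (see [DL]). It therefore suffices to make the constructions functorially for a transitive $\Gamma$-set $O$.

Let $\mathcal C(O)$ be the algebraic groupoid over $\mathbb Q$ with object set $O$ and morphism varieties $C(a,b)$. Its complex points map naturally to the action groupoid of $G$ on $\mathcal Q(O)$, by an equivalence on classifying spaces. Hence $E(O)_\ell$ is naturally the homotopy type of the simplicial scheme $N\mathcal C(O)_{\mathbb C_p}$, where $N$ denotes the nerve. The map $\kappa$ comes from the functor $\mathcal C(O)\to G$. This proves i).

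Let $\mathcal C^+(O)$ be the subgroupoid with morphism spaces $C(a,b)^{\rm an}\cap\mathbb B$. Each is a translate, by an element of $\Gamma\subset\mathbb B$, of a polydisc as in Lemma 1.2.1. Take its nerve, extend scalars to $\mathbb C_p$, and replace each affinoid by the spectrum of its ring of functions. This gives a simplicial scheme $N^+(O)$ and a map
$$N^+(O)\to N\mathcal C(O)_{\mathbb C_p},$$
strictly functorial in $O$ and equivariant for $\mathrm{Gal}$.

Since $\ell\neq p$, the spectrum of a Tate algebra over $\mathbb C_p$ has the $\mathbb F_\ell$-cohomology of a point ([Hu: §3.2], [Be: §5]). So $N^+(O)$ has the homotopy type of the simplicial set $[k]\mapsto O^{k+1}$, which is contractible. This defines $s_O$.

The composite with $\kappa$ factors, functorially in $O$, through the same construction for the group $G^{\rm an}\cap\mathbb B$. That is contractible for the same reason. □

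Return to the situation of Theorem 1.1.3. Since $\kappa s_Y$ is null-homotopic, $\beta s_Y$ lifts to a map
$$f_\ell:T\to Z_\ell,\qquad \iota f_\ell\simeq\beta s_Y.$$
The section $s_{Y'}$ is inverse to $q'$. Naturality therefore gives
$$\iota f_\ell\bar u\simeq\beta\,E(u)\,s_{Y'}\simeq b\quad\text{in }[M,(B\mathfrak P)_\ell].\tag{1.2.3}$$
Because two primes $p$ are available, we have such an $f_\ell$ for *every* $\ell$.

**(1.3) Weights.** The maps $f_\ell^*$ need not preserve rational cohomology. We show that they all belong to one rational family. Splitting a filtration multiplicatively by Frobenius, as we do here, is a device of Deligne and Sullivan from rational homotopy theory.

**Proposition 1.3.1.** *There are an affine space $\Theta$ over $\mathbb Q$ and a family of graded ring homomorphisms*
$$\rho_\theta:H^*(Z;\mathbb Q)\to H^*(T;\mathbb Q),$$
*polynomial in $\theta\in\Theta$, such that:*

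i) *$\bar u^*\rho_\theta\,\iota^*=b^*$ for all $\theta$;*

ii) *for each $\ell$, there is $\theta_\ell\in\Theta(\mathbb Q_\ell)$ with $\rho_{\theta_\ell}=f_\ell^*$.*

*Proof.* Choose $d\ge\dim Y,\dim Y'$. Let $H$ be the finite-dimensional quotient of $H^*(E(Y);\mathbb Q)$ by the classes of degree greater than $d$. The skeleta $Y^i$ give a spectral sequence with
$$E_1^{i,j}=\bigoplus H^j(BH_\Lambda;\mathbb Q),$$
the sum being over the orbits of $i$-cells. The cohomology of $BH_\Lambda$ injects into that of the classifying space of a maximal torus. In particular $E_1^{i,j}=0$ for odd $j$.

Let $R_kH^m$ be the kernel of restriction to $E(Y^{m-2k-1})$. Then $R_{-1}=0$, and $R_kH^m/R_{k-1}H^m=E_\infty^{m-2k,2k}$. Since $E_2^{m,0}=H^m(T;\mathbb Q)$, the space $R_0$ is the image of $q^*$. The existence of $s_Y$ shows that $q^*$ is injective, so we identify $R_0$ with $H^*(T;\mathbb Q)$.

Let $\Theta$ be the set of degree-preserving derivations $\theta$ of $H$ satisfying
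$$(\theta-k)R_k\subset R_{k-1},\qquad \theta=k\ \text{ on }\kappa^*H^{2k}(BG),\qquad E(u)^*\circ\theta=0\tag{1.3.2}$$
for all $k\ge 0$. These conditions, and the Leibniz rule, are affine-linear equations over $\mathbb Q$.

To solve them over $\mathbb Q_\ell$, choose maximal $\mathbb Q$-tori in $G$ and in the finitely many groups $H_\Lambda$ above. Let $\varphi\in\mathrm{Gal}$ lift a positive power of Frobenius and fix splitting fields of these tori. There is a power $\lambda\ne1$ of $p$ such that $\varphi$ acts by $\lambda^k$ on $H^{2k}(BG;\mathbb Q_\ell)$ and on each $H^{2k}(BH_\Lambda;\mathbb Q_\ell)$.

By naturality, $\varphi$ acts on the spectral sequence. So it preserves $R_\bullet\otimes\mathbb Q_\ell$ and acts on $R_k/R_{k-1}$ by $\lambda^k$. These scalars are distinct, and $\varphi$ is a ring automorphism. Its eigenspaces therefore form a ring grading that splits $R_\bullet$.

Let $\theta_\ell$ act by $k$ on the $\lambda^k$-eigenspace. It is a derivation satisfying the first two conditions in (1.3.2). It satisfies the third because $\varphi$ acts trivially on $H^*(E(Y'))=H^*(M)$. Thus $\Theta$ is a nonempty affine space over $\mathbb Q$.

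Any $\theta\in\Theta$ is semisimple, with eigenvalues in $\{0,\dots,d\}$ and kernel $R_0$. Its eigenspaces form a ring grading. Hence the projection
$$\varepsilon_\theta=\prod_{k=1}^d(1-\theta/k):H\to R_0=H^*(T;\mathbb Q)$$
is a ring homomorphism, and it kills $\kappa^*H^{>0}(BG)$.

By Borel's theorem, $\iota^*$ identifies $H^*(Z;\mathbb Q)$ with the quotient of $H^*(B\mathfrak P;\mathbb Q)$ by the ideal generated by $H^{>0}(BG;\mathbb Q)$. We can therefore define $\rho_\theta$ by
$$\rho_\theta\,\iota^*=\varepsilon_\theta\,\beta^*.$$

The third condition in (1.3.2) gives $E(u)^*\varepsilon_\theta=E(u)^*$, and i) follows. Finally, $s_Y^*$ is the identity on $R_0$ and kills the other eigenspaces of $\varphi$, since $s_Y$ is equivariant. So $s_Y^*=\varepsilon_{\theta_\ell}$, which gives ii). □

**(1.4) Approximation.** Write $\widehat U=\prod_\ell U_\ell$ for a simply connected space $U$ of finite type. Then $[T,\widehat U]$ is a profinite set. It is the limit of the finite sets $[T,U_\alpha]$, where $\widehat U$ is represented by a system of spaces $U_\alpha$ with finite total homotopy.

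The ring $H^*(Z;\mathbb Z)$ is torsion-free. By Borel's theorem,
$$H^*(Z;\mathbb Q)=\mathbb Q[x_1,\dots,x_h]/(r_1,\dots,r_h),$$
where the $x_i$ are integral classes of even degrees $a_i\ge2$, and the $r_j$ are a regular sequence of integer polynomials of degrees $b_j\ge4$. Let $H_{\mathbb Z}$ denote $H^*(T;\mathbb Z)$ modulo torsion.

**Lemma 1.4.1.** *Let $\mathcal U$ be a neighborhood of $\hat f=(f_\ell)$ in $[T,\widehat Z]$. There is an integer $n_0\ge1$ with the following property. Suppose that $\rho:H^*(Z;\mathbb Q)\to H^*(T;\mathbb Q)$ is a graded ring homomorphism with*
$$\rho(x_i)\in H_{\mathbb Z},\qquad \rho(x_i)\equiv\hat f^*x_i\pmod{n_0H_{\mathbb Z}\otimes\widehat{\mathbb Z}}$$
*for all $i$. Then $\rho=f^*$ for a map $f:T\to Z$ whose completion lies in $\mathcal U$.*

*Proof.* We may assume that $T$ is a finite ordered simplicial complex. For a ring $R$, let $P(R)$ be the homotopy fiber of
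$$(r_j):\prod K(R,a_i)\to\prod K(R,b_j).$$
In the standard simplicial model, a map $T\to P(R)$ is a solution in normalized $R$-valued cochains on $T$ of
$$\delta\xi_i=0,\qquad \delta\eta_j=r_j(\xi).\tag{1.4.2}$$
Here we fix an order for the factors of each monomial. The completion of $P(\mathbb Z)$ is the system $\{P(\mathbb Z/n)\}$.

The classes $x_i$ give a map $Z\to P(\mathbb Z)$ of simply connected spaces of finite type. It is a rational equivalence because the $r_j$ form a regular sequence.

*Step 1: it suffices to prove the lemma for maps to $P(\mathbb Z)$.* The Moore–Postnikov tower of $Z\to P(\mathbb Z)$ consists of principal fibrations $U'\to U$, classified by maps $U\to K(\pi,j)$ with $\pi$ finite. Only finitely many stages affect maps from $T$.

At one such stage, the classifying map factors through $U_\alpha$ for all large $\alpha$. The homotopy fibers $U'_\alpha$ of $U_\alpha\to K(\pi,j)$ represent $\widehat U{}'$, and $U'$ is the homotopy pullback $U\times_{U_\alpha}U'_\alpha$. Suppose that $g:T\to U$ and $\hat g':T\to\widehat U{}'$ agree in $[T,U_\alpha]$. The pullback property then gives a lift of $g$ to $U'$ that agrees with $\hat g'$ in $[T,U'_\alpha]$.

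Thus every map to $P(\mathbb Z)$ close enough to the image of $\hat f$ lifts to a map in $\mathcal U$.

*Step 2: maps to $P(\mathbb Z)$.* The class of $\hat f$ in $[T,P(\mathbb Z/n)]$ is represented by a nonempty finite set of solutions of (1.4.2). Passing to the inverse limit gives a solution $(\hat\xi,\hat\eta)$ over $\widehat{\mathbb Z}$ that represents all these classes. Given $n$, we must find an integral solution congruent to it modulo $n$ and inducing $\rho$.

Let $e$ annihilate the torsion of $H^*(T;\mathbb Z)$, and take $n_0=ne$. The surjection from integral cocycles to $H_{\mathbb Z}$ splits. So $\rho(x_i)$ is represented by an integral cocycle $\xi_i\equiv\hat\xi_i\pmod{ne}$. Choose integral cochains $\eta'_j\equiv\hat\eta_j\pmod{ne}$. Then
$$r_j(\xi)-\delta\eta'_j=ne\,z_j$$
for integral cocycles $z_j$.

Since $\rho$ is a ring homomorphism, the class of $z_j$ is torsion. Hence $ez_j=\delta w_j$ for an integral cochain $w_j$. The pair $(\xi,\eta'+nw)$ is the required solution. □

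**(1.5) Proof of Theorem 1.1.3.** The space $B\mathfrak P$ admits a rational equivalence to a product of spaces $K(\mathbb Z,2k)$. By obstruction theory, only finitely many classes in $[M,B\mathfrak P]$ induce $b^*$ on rational cohomology.

Sullivan's Hasse principle [Su: Theorem 3.2] says that maps from a finite complex to a simply connected space of finite type are homotopic if they become so after profinite completion. So some neighborhood of $b$ in $[M,\widehat{B\mathfrak P}]$ excludes all the other classes in this finite set. By (1.2.3), its inverse image $\mathcal U\subset[T,\widehat Z]$ is a neighborhood of $\hat f$. Take $n_0$ from Lemma 1.4.1.

Choose coordinates $\Theta\cong\mathbb A^m$. Let $\Sigma$ be a finite set of primes containing those that divide $n_0$ or a denominator of the polynomial maps $\theta\mapsto\rho_\theta(x_i)$, written in a basis of $H_{\mathbb Z}$. The ring $\mathbb Z[\Sigma^{-1}]$ is dense in $\prod_{\ell\in\Sigma}\mathbb Q_\ell$. We may therefore choose $\theta\in\mathbb Z[\Sigma^{-1}]^m$ so close to the $\theta_\ell$ that
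$$\rho_\theta(x_i)-f_\ell^*x_i\in n_0H_{\mathbb Z}\otimes\mathbb Z_\ell\qquad(\ell\in\Sigma).$$
At the other primes, $\rho_\theta(x_i)$ is integral and $n_0$ is a unit.

Lemma 1.4.1 now gives $f:T\to Z$ in $\mathcal U$ with $f^*=\rho_\theta$. By Proposition 1.3.1 i), $\iota f\bar u$ induces $b^*$ on rational cohomology. By the choice of $\mathcal U$, it is homotopic to $b$. □

## 2. Period maps at the boundary

In this section we extend the conjugate of the Hodge filtration continuously to the boundary. Its boundary values are the conjugates of the *naive limits* of Kerr and Pearlstein [KP]. Their relation to the monodromy near a fiber of the completed period map was studied by Green, Griffiths and Robles [GGR]. We prove the statements we need.

**(2.1) Notation.** Let $G\to\operatorname{Aut}(V,Q)$ be a rational representation with finite kernel. Let $D$ be a $\Gamma$-stable union of components of a $G(\mathbb R)$-orbit of Hodge structures of weight $w$ on $V$, polarized by $Q$. We require that the *grading operator*, which acts by $a-b$ on $V^{a,b}$, lie in $\mathfrak g_{\mathbb C}$. This covers period domains, Mumford–Tate domains, and Hermitian symmetric domains (with $V=\mathfrak g$).

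Fix a base point of $D$. The compact dual is $\check D=G/\mathfrak P$. The conjugate filtrations form $\check D^-=G/\mathfrak P^-$, where $\mathfrak P^-$ is the complex conjugate of $\mathfrak P$. The centralizer $K_{\mathbb C}=\mathfrak P\cap\mathfrak P^-$ of the grading operator is a Levi subgroup of both.

Topological principal bundles for $K_{\mathbb C}$, $\mathfrak P$ and $\mathfrak P^-$ are thus equivalent notions. The homotopy equivalences
$$\check D\leftarrow G/K_{\mathbb C}\to\check D^-\tag{2.1.1}$$
match the three tautological bundles.

Let $\overline S$ be a connected projective manifold, and $S$ the complement of a simple normal crossing divisor. Our variation is given by a principal $\Gamma$-covering $\widehat S\to S$ and an equivariant horizontal holomorphic map $\Phi:\widehat S\to D$. The local monodromies are quasi-unipotent, hence unipotent by (L).

Take coordinates $t$ centered at a point of $\overline S$, with divisor $t_1\cdots t_r=0$. For $j\le r$, write $t_j=e^{2\pi iz_j}$ and $z_j=x_j+iy_j$, and let $N_j\in\mathfrak g$ be the logarithm of the $j$-th monodromy. By the nilpotent orbit theorem ([Sc], [CK]),
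$$\Phi=\exp\Big(\sum z_jN_j\Big)\psi(t),$$
with $\psi$ holomorphic at $0$.

The filtration $F_0=\psi(0)$ and the monodromy weight filtration $W$ form a mixed Hodge structure. It is polarized by every positive combination of the $N_j$. Let $V_{\mathbb C}=\bigoplus I^{a,b}$ be its Deligne bigrading, for which each $N_j$ has type $(-1,-1)$. Put
$$F_\infty^p=\bigoplus_{b\le w-p}I^{a,b},\qquad A_0^p=\overline{F^p_\infty}=\bigoplus_{a\le w-p}I^{a,b}.\tag{2.1.2}$$
The last equality holds because $\overline{I^{a,b}}\equiv I^{b,a}$ modulo terms with both indices smaller. The filtration $A_0$ is stable under the $N_j$. It is *opposite* to $F_0$, meaning that $V_{\mathbb C}=F_0^p\oplus A_0^{w-p+1}$ for all $p$.

Near $0$ we can write uniquely $\psi(t)=g(t)F_0$, where $g(t)-1$ strictly lowers the index $a$. As in [CK: §2],
$$g(t)\text{ commutes with }N_j\text{ when }t_j=0.\tag{2.1.3}$$
Indeed, horizontality says that $g^{-1}N_jg$ lowers $a$ by at most one when $t_j=0$, while $g^{-1}N_jg-N_j$ lowers it by at least two.

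**(2.2) The limit of a nilpotent orbit.** We use Plücker coordinates. Fix $p$, and put $V'=\bigwedge^eV$ with $e=\dim F^p$. After a Tate twist, $V'$ is effective of some weight $m$, with $h^{m,0}=h^{0,m}=1$.

The line $\bigwedge^eF_0^p$ equals $I^{m,k}(V')$ for some $k\ge0$. Let $v$ span it, and put $N=\sum N_j$. Then $N^kv\neq0$, and
$$\textstyle\bigwedge^eF^p_\infty=\bigoplus_aI^{a,0}(V')=I^{m-k,0}(V')=\mathbb C\,N^kv.\tag{2.2.1}$$

**Lemma 2.2.2.** *As all $y_j\to\infty$, at arbitrary relative rates, $\exp(i\sum y_jN_j)F_0\to F_\infty$.*

*Proof.* For a multi-index $\mu$, write $N_\mu=\prod N_j^{\mu_j}$. Then
$$\exp\Big(i\sum y_jN_j\Big)v=\sum_{|\mu|\le k}\frac{i^{|\mu|}y^\mu}{\mu!}N_\mu v.$$
For $|\mu|=k$ we have $N_\mu v=c_\mu N^kv$, by (2.2.1).

Pass to $\mathrm{Gr}^WV'$ and apply the Descent Lemma ([CKS: 1.16]; see also [Ca: §3]). It states that the image of $N_j$, with the form $(N_jv_1,N_jv_2)\mapsto Q(v_1,N_jv_2)$, is again a mixed Hodge structure polarized by the same open cone, with weight lowered by one.

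By iteration the same holds for the image of $N_\mu$. There $N_\mu v$ is primitive, since $N^{k-|\mu|+1}N_\mu v=0$. So if $N_\mu v\ne0$, then
$$\pm\, i^{m-k}\,Q\big(v,\,N^{k-|\mu|}N_\mu\bar v\big)>0,$$
with a sign depending only on $|\mu|$. Two things follow.

First, the nonzero $c_\mu$ all have the same argument. The terms of degree $k$ therefore do not cancel, and their sum is comparable in size to the largest $y^\mu$ with $c_\mu\ne0$.

Second, if $|\mu|<k$ and $N_\mu v\ne0$, then $N^{k-|\mu|}N_\mu v\ne0$. So there is $\mu'\ge\mu$ with $|\mu'|=k$ and $c_{\mu'}\ne0$, and then $y^\mu/y^{\mu'}\to0$.

Hence the terms of degree $k$ dominate, and the line converges to (2.2.1). □

**(2.3) Extension of the conjugate filtration.** Let $\mathcal G=G\times^\Gamma\widehat S$ be the flat principal bundle on $S$, with $G$ acting on the left. It has equivariant maps
$$F:\mathcal G\to\check D,\quad[g,x]\mapsto g\Phi(x),\qquad\qquad \alpha:\mathcal G\to\check D^-,\quad[g,x]\mapsto g\overline{\Phi(x)}.$$

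For $s\in[0,1]$, the formula
$$e_s(t)=\Big[\exp\Big(-\sum(x_j+isy_j)N_j\Big),\,z\Big]$$
gives a single-valued section over the punctured chart. We extend $\mathcal G$ to a bundle $\mathcal G_s$ on $\overline S$ by declaring these sections to extend.

A change of coordinates adds a holomorphic function to each $z_j$, and the $N_j$ commute. The transition functions are therefore continuous in $(t,s)$. So the $\mathcal G_s$ form one principal bundle on $\overline S\times[0,1]$.

The bundle $\mathcal G_1$ is Deligne's extension. Since $F(e_1)=\psi$, the map $F$ extends to it, and defines a principal $\mathfrak P$-bundle $\mathcal P^{\rm can}$ on $\overline S$. The bundles associated with $\mathcal P^{\rm can}$ are the *canonical extensions* $\mathcal E^{\rm can}$. They include the extended Hodge bundles $\mathcal F^{p,\rm can}$.

**Proposition 2.3.1.** *The map $\alpha$ extends continuously to the family $\{\mathcal G_s\}$, with $\alpha(e_s(0))=A_0$. For every $s$, the resulting reduction of $\mathcal G_s$ to $\mathfrak P^-$ corresponds to $\mathcal P^{\rm can}$.*

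*Proof.* Put $h=\exp\big(i(1+s)\sum y_jN_j\big)$. The complex conjugate of $\alpha(e_s(t))$ is
$$h\,g(t)F_0=\big(h\,g(t)\,h^{-1}\big)\,hF_0.$$

Write $g=\sum_{J\subset\{1,\dots,r\}}g_J$. Here $g_J$ collects the terms of the Taylor series that involve $t_j$, for $j\le r$, exactly when $j\in J$. By (2.1.3), $g_J$ commutes with $N_j$ for $j\notin J$. Thus $hg_\emptyset h^{-1}=g_\emptyset\to1$ as $t\to0$. For $J\ne\emptyset$ there is a constant $C$ with
$$hg_Jh^{-1}=O\Big(\prod_{j\in J}y_j^Ce^{-2\pi y_j}\Big)\to0.$$

With Lemma 2.2.2, this gives $\alpha(e_s(t))\to A_0$, uniformly in $s$. So $\alpha$ has a limit at every boundary point along the dense interior, and hence extends continuously.

On $\mathcal G_1$, the filtrations $F$ and $\alpha$ are everywhere opposite, by (2.1.2). They determine a continuous, equivariant grading operator. Over $S$ it takes values in the conjugacy class $G/K_{\mathbb C}$. That class is semisimple, hence closed, so the same holds over $\overline S$.

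We obtain a reduction of $\mathcal G_1$ to $K_{\mathbb C}$ that induces both $\mathcal P^{\rm can}$ and the reduction defined by $\alpha$. This proves the last assertion for $s=1$. It follows for all $s$ by homotopy invariance. □

Let $L\to\overline S$ be the real oriented blow-up, in which each $t_j$ with $j\le r$ is replaced by polar coordinates. It is a compact semialgebraic manifold with corners whose interior is $S$. The covering $\widehat S$ extends to a covering $\widehat L\to L$.

The section $e_0$ extends over $L$, so the pullback of $\mathcal G_0$ to $L$ is $G\times^\Gamma\widehat L$. Consequently $\overline\Phi$ extends to a continuous $\Gamma$-map
$$A:\widehat L\to\check D^-.\tag{2.3.2}$$
Over the center of our chart, its value is $\exp(\sum x_jN_j)A_0=A_0$.

**(2.4) Constancy on fibers.** The Griffiths bundle is $\bigotimes_p\det\mathcal F^{p,\rm can}$. We recall the following known fact (compare [GGR], [BFMT]).

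(2.4.1) *Let $C\subset\overline S$ be an irreducible complete curve on which the Griffiths bundle has degree zero. Consider the stratum of $\overline S$ containing the generic point of $C$. Then the Hodge filtration on $\mathrm{Gr}^W$ is locally constant along the part of $C$ in that stratum.*

Indeed, on the closure of the stratum $g(t)$ preserves $W$, by (2.1.3). So $F$ induces on $\mathrm{Gr}^W$ the canonical extensions of the graded polarizable variations. The degree in question is thus the sum of their Griffiths degrees. Each of these is the integral of a semipositive curvature form, which vanishes only if the Hodge filtration is flat (see [Pe]).

**Proposition 2.4.2.** *Let $\pi:\overline S\to T$ be a morphism of varieties such that the Griffiths bundle has degree zero on every contracted curve. Then $A$ is constant on the connected components of the fibers of $\widehat L\to T$.*

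*Proof.* Partition a fiber of $\pi$ into finitely many smooth locally closed subvarieties, each lying in a stratum. By (2.4.1), the Hodge filtration on $\mathrm{Gr}^W$ is locally constant on each piece.

Work on one piece, in the notation of (2.2). Let $v$ be a holomorphic generator of $\bigwedge^e\psi^p$, and let $v'$ be a derivative of $v$ along the piece. The integer $k$ and the filtration $W$ are locally constant. Horizontality gives $v'\in F^{m-1}$.

The line spanned by $v$ in $\mathrm{Gr}^W_{m+k}V'$ is constant. So for some scalar function $c$,
$$v'-cv\in F^{m-1}\cap W_{m+k-1}=\bigoplus_{b\le k}I^{m-1,b}(V').$$
The operator $N^k$ maps this space into $I^{m-k-1,0}(V')$, which is zero by (2.2.1). Hence $(N^kv)'=cN^kv$, and the line (2.2.1) is locally constant.

It follows that $A$ is locally constant over each piece. It therefore takes only countably many values on a fiber of $\widehat L\to T$. A continuous map from a connected space to a manifold with countable image is constant. □

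## 3. The descent theorem

**(3.1) Statement.** We keep the notation of Section 2. The following contains Theorem A as the case $T=S^*$.

**Theorem 3.1.1.** *Assume* (L). *Let $\pi:\overline S\to T$ be a morphism onto a projective variety, with connected fibers, such that the Griffiths bundle has degree zero on every contracted curve. Then there is a continuous map $f:T\to\check D$ such that $\mathcal P^{\rm can}$ is topologically isomorphic to the pullback of $G\to\check D$ by $f\circ\pi$.*

To apply Theorem 1.1.3 to the map $A$, we must construct $\Gamma$-complexes over $T$ and $\overline S$.

**(3.2) An equivariant Stein factorization.** "Definable" refers to the o-minimal structure $\mathbb R_{\rm an,exp}$. Semialgebraic sets suffice until Section 4.

**Lemma 3.2.1.** *Let $\varpi:L\to T$ be a continuous definable surjection of compact definable sets, with connected fibers. Let $\widehat L\to L$ be a principal $\Gamma$-covering. Let $Y$ be the set of connected components of fibers of $\widehat L\to T$, with the quotient topology. Then $Y$ is a $\Gamma$-complex, and $\Gamma\backslash Y=T$.*

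*Proof.* Triangulate $T$ so that $\varpi$ is trivial over each open simplex $\sigma^\circ$ [vdD: Chapters 8, 9]. Let $O_\sigma$ be the set of components of the part of $\widehat L$ over the open star of $\sigma$.

The direct image of the constant sheaf $\mathbb Z$ from $\widehat L$ is a local system on $L$. Push it forward to $T$. By proper base change, the result is constant on each open simplex, and its stalk at $t$ consists of the integer-valued functions on $\pi_0(\widehat L_t)$. For such a sheaf, the sections over the star of $\sigma$ map isomorphically to the stalk at any $t\in\sigma^\circ$ [KS: 8.1.4]. Hence
$$\pi_0(\widehat L_t)\to O_\sigma\ \text{ is bijective for }t\in\sigma^\circ.$$
Since the fibers of $\varpi$ are connected, $\Gamma$ is transitive on $O_\sigma$.

For a face $\tau$ of $\sigma$, the inclusion of stars gives a map $O_\sigma\to O_\tau$. Gluing the spaces $O_\sigma\times\sigma$ along these maps produces a $\Gamma$-complex with underlying set $Y$ and orbit space $T$. It remains to show that $\omega:\widehat L\to Y$ is a quotient map for this cell topology.

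Triangulate $L$ compatibly with the sets $\varpi^{-1}(\sigma^\circ)$, and lift the triangulation to $\widehat L$. Then $\omega$ sends each open simplex into one open cell $\{o\}\times\sigma^\circ$. Suppose that a sequence $x_n$ in such a simplex converges to a point $x$ over $\tau^\circ$. Eventually $x_n$ lies in the component of $x$ over the star of $\tau$. So $o$ maps to that component, and $\omega(x_n)\to\omega(x)$. Since the triangulation is locally finite, $\omega$ is continuous.

Finally, fix a cell $\{o\}\times\sigma^\circ$. By transitivity, each of the finitely many open simplices of $L$ over $\sigma^\circ$ has a lift mapping into this cell. The closures of these lifts form a compact set whose image contains the closed cell. As this holds for every cell, $\omega$ is a quotient map. □

**(3.3) Proof of Theorem 3.1.1.** Take $L$ to be the real oriented blow-up. The maps $L\to\overline S$ and $L\to T$ have connected fibers. Lemma 3.2.1 gives $\Gamma$-complexes $Y'$ and $Y$ over $\overline S$ and $T$, and a continuous $\Gamma$-map $u:Y'\to Y$ inducing $\pi$.

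The stabilizer of a point of $Y'$ is generated by the commuting local monodromies $\exp N_j$, so it is unipotent. By Proposition 2.4.2, $A$ factors through a continuous $\Gamma$-map $Y\to\check D^-$.

We identify the map $b$ of (1.1.1). Consider the natural $G$-map
$$G\times^\Gamma\widehat L\to\mathcal Q(Y').\tag{3.3.1}$$
Over the center of a chart, a fiber of the proper surjection $G\times^\Gamma\widehat L\to\mathcal G_0$ consists of the points
$$\Big[g\exp\Big(-\sum x_jN_j\Big),\,x\Big],\qquad x\in\mathbb R^r.$$
All these $x$ have the same image in $Y'$. The Zariski closure of its stabilizer contains every $\exp(\sum x_jN_j)$. So (3.3.1) is constant on the fiber, and it factors through a continuous $G$-map $\mathcal G_0\to\mathcal Q(Y')$.

The composite of this map with $\mathcal Q(Y')\to\check D^-$ is $\alpha$. By Lemma 1.1.2 and Proposition 2.3.1, $b$ classifies the $\mathfrak P^-$-bundle corresponding to $\mathcal P^{\rm can}$.

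Theorem 1.1.3, with $Z=\check D^-$, now gives a map $T\to\check D^-$ whose composite with $\pi$ induces that bundle. Composing with the equivalences (2.1.1) gives $f$. □

**Corollary 3.3.2.** *Under* (L), *the trivial bundle $S^*\times V_{\mathbb C}$ has a filtration by topological subbundles whose pullback to $\overline S$ is isomorphic to Deligne's extension with its Hodge filtration. In particular, the integral Chern classes of the $\mathcal F^{p,\rm can}$ lie in $\pi^*H^*(S^*;\mathbb Z)$.*

*Proof.* Pull back the tautological filtration of $\check D\times V_{\mathbb C}$ by $f$. □

## 4. Locally symmetric varieties

Now let $G$ be semisimple with Hermitian symmetric space $D=G(\mathbb R)^0/K$. Let $\Gamma\subset G(\mathbb R)^0$ be an arithmetic group satisfying (L); it is then neat. Fix a smooth projective toroidal compactification $X^{\rm tor}$ of $X=\Gamma\backslash D$ with simple normal crossing boundary.

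**(4.1) The toroidal extension.** Take $V=\mathfrak g$, $\widehat S=D$, $\overline S=X^{\rm tor}$ and $T=X^*$.

Here $\mathcal E^{\rm can}=\mathcal E^{\rm tor}$. Indeed, the frames $e_1$ are invariant under $\exp(\sum\mathbb CN_j)$, and such frames generate Mumford's extension (see [Z2: 4.3]). The Griffiths bundle is the square of the log canonical bundle, which comes from $X^*$ [Mu: 3.4]. The map $X^{\rm tor}\to X^*$ has connected fibers because $X^*$ is normal.

So the construction of (3.3) applies. It gives $Y'\to Y\to\check D^-$, where $Y'$ lies over $X^{\rm tor}$ and $Y$ over $X^*$.

**(4.2) The reductive Borel–Serre extension.** We use the notation of [Z2: 2.3]. Thus $\overline X=\Gamma\backslash\overline D$ is the Borel–Serre compactification. A rational parabolic subgroup $P$ has unipotent radical $W_P$, face $e(P)$ and corner $D(P)$. The space $\overline X^{\rm red}$ is obtained by collapsing the $W_P(\mathbb R)$-orbits in each $e(P)$. The maps from $\overline X$ to $\overline X^{\rm red}$ and to $X^*$ have connected fibers, and the second factors through the first [Z2: 2.3, 3.5.4].

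These maps are definable. The space $\overline X$ is a compact real-analytic manifold with corners. The definable structure it induces on $X$ agrees with the algebraic one [BKT: Theorems 1.1, 1.3]. The graph of $\overline X\to X^*$ is then definable, being the closure of the graph of the identity of $X$. Finally, $\overline X^{\rm red}$ is the quotient of $\overline X$ by a closed definable equivalence relation, so it is definable [vdD: Chapter 10, 2.15].

Apply Lemma 3.2.1 to $\overline X\to\overline X^{\rm red}$. We get a $\Gamma$-complex $Y''$ whose stabilizers are the unipotent groups $\Gamma\cap W_P$.

Apply it also to $\overline X\to X^*$, using a triangulation of $X^*$ that serves for $L$ as well. Both $\overline D$ and $\widehat L$ are manifolds with corners with interior $D$. The sets $O_\sigma$ can therefore be computed in $D$, and we get the same complex $Y$ as before. We thus have continuous $\Gamma$-maps
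$$\overline D\to Y''\to Y\to\check D^-.$$
Call the composite $\overline A$. On $D$ it is the conjugate Borel embedding. By density, it is $W_P(\mathbb R)$-equivariant on $D(P)$.

We recall how bundles pass to $\overline X^{\rm red}$. Suppose that a $\Gamma$-equivariant principal bundle on $\overline D$ has actions of $W_P(\mathbb R)$ over invariant neighborhoods of the faces $e(P)$. Suppose these are compatible with $\Gamma$ and with the inclusions among the $W_P$. Divide by $W_P(\mathbb R)$ over each $e(P)$, and then by $\Gamma$. The result is a principal bundle on $\overline X^{\rm red}$, which we call the *descent*.

It is locally trivialized by $W_P(\mathbb R)$-invariant sections. These exist because $D(P)$ is the product of $W_P(\mathbb R)$ with a slice. The same construction works over $\overline D\times[0,1]$.

The $K$-bundle $G(\mathbb R)^0\to D$ extends by the geodesic action to such a bundle $\mathcal K$ on $\overline D$. The bundles $\overline{\mathcal E}^{\rm red}$ are those associated with the descent of $\mathcal K$ ([GT: §9], [Z1: 1.10]).

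**Proposition 4.2.1.** *The map $b:\overline X^{\rm red}\to B\mathfrak P^-$ attached by* (1.1.1) *to $Y''\to Y$ classifies the descent of $\mathcal K\times^K\mathfrak P^-$.*

*Proof.* Let $\gamma$, in $\Gamma$ or in $W_P(\mathbb R)$, act on the trivial $G$-bundle by $(g,x)\mapsto(g\gamma^{-1},\gamma x)$. Since $\Gamma\cap W_P$ is Zariski dense in $W_P$, the map $G\times\overline D\to\mathcal Q(Y'')$ factors through the descent of this bundle. By Lemma 1.1.2, $b$ classifies the descent of
$$\mathcal P^-=\overline A^{\,*}(G\to\check D^-).$$
Over $D$, the bundles $\mathcal P^-$ and $\mathcal K\times^K\mathfrak P^-$ are $G(\mathbb R)^0$-equivariantly isomorphic.

Saper [Sa: §6] constructed a $\Gamma$-equivariant deformation retraction $r_s$ of $\overline D$ onto a central tile contained in $D$. Here $r_0=\mathrm{id}$ and $r_1(\overline D)\subset D$. On the tile of a parabolic subgroup, it moves points by the geodesic action of that subgroup.

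The tiles of the parabolic subgroups contained in $P$ are $W_P(\mathbb R)$-stable, and they cover a neighborhood of $e(P)$. Their geodesic actions commute with $W_P(\mathbb R)$. So $r_s$ is $W_P(\mathbb R)$-equivariant on that neighborhood.

Pull back either bundle by this homotopy, and descend it to $\overline X^{\rm red}\times[0,1]$. We see that its descent is isomorphic to the descent of its pullback by $r_1$. The two pullbacks by $r_1$ are equivariantly isomorphic, since $r_1$ takes values in $D$. □

*Proof of Theorem B.* Apply Theorem 1.1.3 to $Y'\sqcup Y''\to Y\to\check D^-$, so that $M=X^{\rm tor}\sqcup\overline X^{\rm red}$. The restrictions of $b$ to the two pieces were identified in (3.3) and Proposition 4.2.1. Compose the resulting map $X^*\to\check D^-$ with (2.1.1). □

**(4.3) Consequences and limitations.**

**Corollary 4.3.1.** *The map $f$ of Theorem B has degree $\chi(X)/\chi(\check D)\ne0$. It induces an injective ring homomorphism $H^*(\check D;\mathbb Z)\to H^*(X^*;\mathbb Z)$. The class $f^*c_i(\check{\mathcal E})$ lifts both $c_i(\mathcal E^{\rm tor})$ and $c_i(\overline{\mathcal E}^{\rm red})$.*

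*Proof.* The canonical extension of the tangent bundle is the logarithmic tangent bundle of $X^{\rm tor}$ [Mu: 3.4]. Its top Chern number is $\chi(X)$, which is nonzero by the Gauss–Bonnet formula. Since $X^{\rm tor}\to X^*$ has degree one, this gives the degree of $f$.

Injectivity follows from Poincaré duality on $\check D$, whose cohomology is torsion-free. The last assertion is immediate from Theorem B. □

(4.3.2) *Remark.* The maps $h:X^{\rm tor}\to\overline X^{\rm red}$ of [GT] commute up to homotopy with the projections to $X^*$. This is because they are defined through the least common modification, which lies over $X^*$ [Z2: 1.1.4]. Under (L), Theorem B therefore gives $h^*\overline{\mathcal E}^{\rm red}\simeq\mathcal E^{\rm tor}$ at once. Zucker's proof of this isomorphism applies at every neat level.

(4.3.3) *Remark.* The descent cannot be made holomorphic. On a Hilbert modular surface, a local automorphic form of non-parallel weight has zero constant term at a cusp. The corresponding line bundle $\mathcal E^{\rm tor}$ is therefore not holomorphically trivial near the fiber over that cusp.

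(4.3.4) *Remark.* Theorem A is false at level 2. On an Enriques surface, twist the constant Hodge structure of an elliptic curve by the nontrivial local system of order two. Then $S^*$ is a point, but $c_1(\mathcal F^1)$ is a nonzero torsion class. We do not know whether a single integer greater than 2 would suffice in (L). The second integer is used only to construct $f_\ell$ when $\ell=p$.
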